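\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Pn}{\mathbb{P}_n^{\ast}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\ts}{\widehat{\tau}^{\ast}}

\begin{document}

\title{Validity of the percentile bootstrap for general semiparametric $M$-estimation, with or without bootstrap consistency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bootstrap intervals for semiparametric $M$-estimators are normally justified by proving that the bootstrap reproduces a limit distribution. This works for regular Euclidean parameters, fails at cube-root rates, and is unavailable when the limit is unknown. We show that percentile intervals do not need it. For an arbitrary estimator computed from independent data, suppose that no single observation has a nonvanishing influence on the bootstrap $p$-value. Then the normal score of that $p$-value is asymptotically a Lipschitz image of a Gaussian variable, with a sharp constant that depends only on the resampling scheme. Consequently, for $\alpha\le1/5$, the percentile interval built from half-samples has asymptotic coverage at least $1-\alpha-\alpha^4/16$ for every such estimator that is asymptotically median unbiased. No rate, limit law, smoothness or entropy condition is involved. The interval shrinks at the rate of the estimator and agrees with the Wald interval in regular problems, and we characterize when it is exact. We also prove that Efron's percentile interval, although based on an inconsistent bootstrap, has at least its nominal asymptotic coverage for the maximum score estimator and for the nuisance function of the Cox model with current status data.
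\end{abstract}

\section{Introduction}

A semiparametric $M$-estimator $(\widehat\theta,\widehat\eta)$ maximizes an empirical criterion over a Euclidean parameter $\theta$ and a function $\eta$. Its sampling distribution is often hard to derive and harder to estimate. The appeal of the bootstrap is that it asks only for a routine that computes the estimator. Cheng and Huang \cite{ch10} justified this practice for $\theta$. They proved that exchangeably weighted bootstraps are consistent when the criterion is smooth, certain empirical processes are well behaved, and $\widehat\eta$ converges faster than $n^{-1/4}$. They left inference for $\eta$ open. Later work has treated moments \cite{c15} and nuisance functions fitted by machine learning \cite{tw24,lh26}. All of these results rest on an asymptotically linear expansion of the estimator.

Without such an expansion, consistency is often false. It fails for the maximum score estimator \cite{ah05} and for the value of a monotone function \cite{k08,sbw10}. The available repairs need more from the user. Subsampling needs a block size and the rate of convergence, or an estimate of it \cite{pr94,bpr99}. Reshaped, smoothed and generative bootstraps need an additional nonparametric estimate suited to the problem \cite{cjn20,sbw10,tydh26}. The most general alternative we know is the HulC of Kuchibhotla, Balakrishnan and Wasserman \cite{kbw24}, which reports the range of a few estimates from disjoint batches. It requires only median unbiasedness, but it pays in length. In regular problems its $95\%$ interval is about $50\%$ longer than the Wald interval, and its refinement in \cite{pk24} is about $25\%$ longer.

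There have been hints that consistency is more than is needed. L\'eger and MacGibbon \cite{lm06} found by simulation that in a cube-root problem the hybrid (basic) interval undercovers badly, whereas the percentile interval overcovers. Numerical evaluation of limit laws shows the same overcoverage for credible intervals for monotone functions \cite{cg21,wg23}, which behave like percentile intervals \cite{gj23}. We prove that these observations are instances of a general law.

Our main result is easiest to state for half-sampling. Let $T_m$ be any estimator of a real number $\tau_0$ from $m$ i.i.d.\ observations. Compute it on random halves of a sample of size $n=2m$, and let $\BC(\alpha)$ be the interval between the $\alpha/2$ and $1-\alpha/2$ quantiles of the results. Suppose that $T_m$ is asymptotically median unbiased and that, with probability tending to one, its leave-one-out values all lie on the same side of $\tau_0$. Then
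\[
\liminf_{n\to\infty}P\bigl(\tau_0\in\BC(\alpha)\bigr)\ge1-\alpha-\alpha^4/16,\qquad 0<\alpha\le1/5 .
\]
At the nominal level $0.95$ the bound exceeds $0.9499996$. The estimator need not have a limit distribution, and the model may change with $n$. For asymptotically linear estimators the interval is equivalent to the Wald interval. Thus a stability condition is enough to remove the loss of length in the HulC, with no tuning.

This follows from a contraction theorem (Theorem \ref{main}), valid for all exchangeable schemes that leave out a fixed positive fraction of the data. For Efron's bootstrap it shows, under the analogous conditions, that the nominal $99\%$ interval covers with probability at least $95\%$. In cube-root problems we prove that no such adjustment is needed (Theorem \ref{cube}). This gives valid pointwise bootstrap inference for $\eta$ in the current status example of \cite{ch10}.

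Several earlier ideas are related to ours. Hartigan \cite{h69} obtained exact intervals from subsample values under symmetry, and characterized joint asymptotic normality of subsample values in \cite{h75}. Wu \cite{w90} proved consistency of the half-sample distribution for asymptotically linear statistics. The Efron--Stein inequality \cite{es81} says that the jackknife overestimates every variance on average, and Theorem \ref{main} can be read as a counterpart for coverage probabilities. The proof has two ingredients. The first sharpens the stability bound for bagging of Soloff, Barber and Willett \cite{sbw24} by the argument behind the level-one inequality of \cite{kkmo07}. The second adapts Bobkov's proof of the Gaussian isoperimetric inequality \cite{b97,bm00} to general product spaces. That linear statistics are extremal among functions with small influences is also the theme of \cite{moo10}, whose invariance principle needs a hypercontractivity assumption that we do not make.

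Section \ref{back} sets up the notation and Section \ref{results} states the main results. Section \ref{verify} shows how to check the influence condition, and Section \ref{seccube} treats cube-root problems. Three semiparametric models are worked out in Section \ref{examples}. Theorems \ref{main} and \ref{cover} are proved in Section \ref{proofs}, and the remaining proofs are in the Appendix.

\section{Background}\label{back}

Let $X_1,\dots,X_n$ be independent elements of an arbitrary measurable space. Except in Sections \ref{seccube}, \ref{cox} and \ref{score}, their laws and the real target $\tau_0$ may depend on $n$. Our conclusions therefore hold uniformly over any family of laws over which the hypotheses hold uniformly. Given weights $W=(W_1,\dots,W_n)$, put $\Pn f=n^{-1}\sum_iW_if(X_i)$. The bootstrap $M$-estimator for a criterion $\ell$ is
\[
(\widehat\theta^\ast,\widehat\eta^\ast)=\mathop{\arg\max}_{\theta\in\Theta,\,\eta\in\mathcal H}\Pn\ell(\theta,\eta),
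\]
and we have in mind a real functional $\ts$ of this pair, such as a coordinate of $\widehat\theta^\ast$ or a value of $\widehat\eta^\ast$.

Only one feature of this construction matters. Call a function of $(W,X_1,\dots,X_n)$ \emph{admissible} if it does not depend on $X_i$ when $W_i=0$. From now on $\ts$ is any real admissible function. All maps are assumed measurable. We write $P$ and $E$ for the joint law of data and weights, and $P^\ast$ and $E^\ast$ when the data are held fixed. The letter $K$ denotes a constant that may change from line to line.

The weights are exchangeable, as in \cite{pw93}. Condition W1 is always in force, and W2 and W3 are assumed where stated.
\begin{enumerate}
\item[W1.] $W$ is exchangeable and independent of the data, $W_i\ge0$ and $\sum_iW_i=n$.
\item[W2.] $n^{-1}\#\{i:W_i>0\}\to q\in(0,1)$ in probability.
\item[W3.] $\sup_nEW_1^4<\infty$ and $n^{-1}\sum_i(W_i-1)^2\to c^2>0$ in probability.
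\end{enumerate}
Efron's bootstrap has $q=1-e^{-1}$ and $c=1$. The Bayesian bootstrap satisfies W3 with $c=1$. \emph{Half-sampling} puts weight $n/m$ on a uniformly chosen subset $S$ of size $m=\lfloor n/2\rfloor$, and has $q=1/2$ and $c=1$. For half-sampling we write $\ts=T_m(X_i:i\in S)$, where $T_m$ is symmetric in its arguments.

Let $\tau^\ast_\gamma=\inf\{t:P^\ast(\ts\le t)\ge\gamma\}$. The percentile interval is
\[
\BC(\alpha)=[\tau^\ast_{\alpha/2},\tau^\ast_{1-\alpha/2}].
\]
For $c=1$ this is the percentile-type set of \cite{ch10}. Define
\[
F^-=1\{\ts<\tau_0\},\qquad F^+=1\{\ts\le\tau_0\},\qquad U_n^\pm=E^\ast F^\pm .
\]
These bootstrap $p$-values control coverage, because
\begin{equation}\label{dual}
\{\tau^\ast_\gamma\le\tau_0\}=\{U_n^+\ge\gamma\},\qquad\{\tau^\ast_\gamma<\tau_0\}\subset\{U_n^-\ge\gamma\}.
\end{equation}

Let $\zeta$ be standard normal, with distribution function $\Phi$ and density $\varphi$. Put $I=\varphi\circ\Phi^{-1}$, with $I(0)=I(1)=0$. This function is concave and satisfies $II''=-1$ on $(0,1)$. We say that a $[0,1]$-valued variable $U$ belongs to $\mathcal C(L)$ if $G(x)=P(U\le\Phi(x))$ satisfies
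\begin{equation}\label{iso}
G(x+Lr)\ge\Phi\bigl(\Phi^{-1}(G(x))+r\bigr)\qquad\text{for all }x\in\R,\ r\ge0 .
\end{equation}
In that case either $U=0$ a.s., or $U=1$ a.s., or
\begin{equation}\label{rep}
U\stackrel{d}{=}\Phi\bigl(Lg(\zeta)\bigr)\quad\text{for a nondecreasing $1$-Lipschitz }g:\R\to\R .
\end{equation}
Indeed, outside the first two cases (\ref{iso}) forces $G(-\infty)=0$ and $G(\infty)=1$. The function $g(y)=L^{-1}\inf\{x:G(x)\ge\Phi(y)\}$ then gives the right law, and (\ref{iso}) gives $g(y+r)\le g(y)+r$. A uniform variable corresponds to $L=1$ and $g(y)=y$.

\section{Main results: Bootstrap validity}\label{results}

Let $F=F(W)$ be admissible with values in $[0,1]$; we suppress the data from the notation. Choose $J$ uniformly among the indices with zero weight. Let $W^{(i)}$ be $W$ with its $i$th and $J$th entries exchanged, and let $W^{(i)}=W$ if no weight is zero. In other words, $X_i$ hands its weight to an observation that was left out. Define
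\[
d_i=E^\ast\{F(W)-F(W^{(i)})\}.
\]
This is the change in $E^\ast F$ when $X_i$ is barred from the resamples, as in the jackknife-after-bootstrap \cite{e92}.
\begin{enumerate}
\item[N.] \emph{Negligible influence condition}: $\Delta_n=\max_{i\le n}|d_i|\to0$ in probability.
\end{enumerate}
We say that $\ts$ satisfies N if both $F^-$ and $F^+$ do.

\begin{theorem}\label{main}
Assume \textup{W2}, and let $F$ be an admissible $[0,1]$-valued function satisfying \textup{N}. Then every limit in distribution of $U_n=E^\ast F$ along a subsequence belongs to $\mathcal C(L)$, where
\[
L=\sqrt{q/(1-q)} .
\]
\end{theorem}

For half-sampling $L=1$. So on the normal scale the half-sample $p$-value is asymptotically never more dispersed than an exact $p$-value. It can only be shifted, and the shift is controlled by the median bias, as the next theorem shows.

\begin{theorem}\label{cover}
Assume \textup{W2} and that $\ts$ satisfies \textup{N}. Let $\beta=\alpha/2$ and $z=\Phi^{-1}(1-\beta)$, and suppose that
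\begin{equation}\label{med}
\liminf_{n\to\infty}\ \min\{P(\ts\le\tau_0),P(\ts\ge\tau_0)\}\ge p
\end{equation}
for some $p\in(\beta,1/2]$. Let $a>0$ be the unique solution of
\[
H(a):=E\min\{\Phi(L(\zeta+a)),1-\beta\}=1-p .
\]
Then
\[
\liminf_{n\to\infty}P\bigl(\tau_0\in\BC(\alpha)\bigr)\ge\Phi(a+z/L)-\Phi(a-z/L)\ge2\Phi(z/L)-1-a^2/4 .
\]
\end{theorem}

Under half-sampling of i.i.d.\ data, the unconditional law of $\ts$ is that of $T_m$. The hypotheses can then be stated without reference to resampling.
\begin{enumerate}
\item[M.] \emph{Median condition}: $\liminf\min\{P(T_m\le\tau_0),P(T_m\ge\tau_0)\}\ge1/2$.
\item[J.] \emph{Jackknife condition}: with probability tending to one, the $m+1$ numbers
\[
T_m(X_j:j\le m+1,\ j\ne i)-\tau_0,\qquad i=1,\dots,m+1,
\]
are all positive, all negative or all zero.
\end{enumerate}

\begin{corollary}\label{half}
Let the data be i.i.d. Assume \textup{M} and either \textup{J} or \textup{N}. For $0<\alpha\le1/5$, the half-sample percentile interval satisfies
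\[
\liminf_{n\to\infty}P\bigl(\tau_0\in\BC(\alpha)\bigr)\ge1-\alpha-\alpha^4/16 .
\]
\end{corollary}

\begin{corollary}\label{efron}
For Efron's bootstrap, assume \textup{N} and \textup{(\ref{med})} with $p=1/2$. Then
\[
\liminf_{n\to\infty}P\bigl(\tau_0\in\BC(0.01)\bigr)>0.95 .
\]
\end{corollary}

We do not know whether the term $\alpha^4/16$ can be deleted. It can of course be absorbed by a slight change of $\alpha$.

The intervals are not long. For any weights and any $x>0$, Markov's inequality gives
\begin{equation}\label{length}
P\bigl(\BC(\alpha)\not\subset[\tau_0-x,\tau_0+x]\bigr)\le P\bigl\{P^\ast(|\ts-\tau_0|>x)\ge\alpha/2\bigr\}\le\frac2\alpha P(|\ts-\tau_0|>x).
\end{equation}
So the half-sample interval shrinks at the rate of $T_m$, whatever that rate is. Suppose next that $T_m=\tau_0+m^{-1}\sum_i\psi(X_i)+o_P(m^{-1/2})$ under a fixed law, where $\psi$ has mean zero and variance $\sigma^2\in(0,\infty)$. Then $\sqrt n(\ts-T_n)=n^{-1/2}\sum_i(W_i-1)\psi(X_i)+o_P(1)$, and the endpoints are $T_n\mp z\sigma/\sqrt n+o_P(n^{-1/2})$, as is well known \cite{w90}.

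Our third theorem identifies all the cases in which the percentile method is exact rather than conservative. What matters is linearity of the sign of the estimation error.

\begin{theorem}\label{exact}
For half-sampling of i.i.d.\ data, the following are equivalent.
\begin{enumerate}
\item[\textup{(a)}] $F^+$ satisfies \textup{N}, and $P(\tau^\ast_\gamma\le\tau_0)\to1-\gamma$ for every $\gamma\in(0,1)$.
\item[\textup{(b)}] There are functions $\psi_n$, with $E\psi_n(X_1)=0$ and $E\psi_n^2(X_1)=1$, such that $Y_n'=m^{-1/2}\sum_{i\le m}\psi_n(X_i)$ converges in distribution to $\zeta$ and
\[
P\bigl(1\{T_m(X_1,\dots,X_m)\le\tau_0\}\ne1\{Y_n'\ge0\}\bigr)\to0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The constant $L$ is sharp for every scheme satisfying W2. Let the data be $N(\tau_0,1)$ and let $\ts$ be the unweighted mean of the observations with $W_i>0$. The hypotheses of Theorem \ref{cover} hold with $p=1/2$. By the central limit theorem for simple random sampling, $U_n^+$ converges in distribution to $\Phi(L\zeta)$. For this statistic Efron's nominal $95\%$ interval has limiting coverage about $86.5\%$.
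\end{remark}

\begin{remark}
Conditions J and N cannot simply be dropped. For data uniform on $(0,\tau_0)$, the estimator $T_m=2^{1/m}\max_iX_i$ is exactly median unbiased. With probability $2^{-n/m}\to1/4$, all its half-sample values lie below $\tau_0$. The limiting coverage is therefore at most $3/4$ for every $\alpha$.
\end{remark}

\section{Verification of condition N}\label{verify}

Let $n_0$ be the number of zero weights, and let $W^{ij}$ be $W$ with entries $i$ and $j$ exchanged. By exchangeability, for every $k\ge1$,
\begin{align}
E^\ast[F(W^{(i)});\,n_0=k]&=\frac1k\sum_{j=1}^nE^\ast[F(W^{ij})1\{W_j=0\};\,n_0=k]\nonumber\\
&=\frac nk\,E^\ast[F(W)1\{W_i=0\};\,n_0=k].\label{swap}
\end{align}

\begin{lemma}\label{check}
Assume \textup{W2}.
\begin{enumerate}
\item[\textup{(i)}] If $E\max_i|F(W)-F(W^{(i)})|\to0$, then $F$ satisfies \textup{N}. In particular, \textup{J} implies \textup{N} for half-sampling of i.i.d.\ data.
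\item[\textup{(ii)}] If $\widetilde F$ satisfies \textup{N} and $E|F-\widetilde F|\to0$, then $F$ satisfies \textup{N}.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from $\Delta_n\le E^\ast\max_i|F(W)-F(W^{(i)})|$. Under half-sampling, the estimates computed from $W$ and from the $W^{(i)}$ are exactly the leave-one-out estimates from the $m+1$ observations indexed by $S\cup\{J\}$. This gives the second claim. For (ii), identity (\ref{swap}) shows that the $d_i$ of $F$ and of $\widetilde F$ differ by at most
\[
\Bigl(1+\frac2{1-q}\Bigr)E^\ast|F-\widetilde F|+2P\bigl(n_0<n(1-q)/2\bigr),
\]
which does not depend on $i$ and is $o_P(1)$.
\end{proof}

For example, J holds if $r_m(T_m-\tau_0)$ has a limit law with no atom at zero and the range of the leave-one-out estimates is $o_P(1/r_m)$. Neither $r_m$ nor the limit law has to be known. By part (ii), it is enough to check this for any statistic whose error has the same sign as that of $T_m$ with probability tending to one. In particular M and N hold for every asymptotically linear estimator with finite positive variance, and hence for the estimators of $\theta$ treated in \cite{ch10}.

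\section{Cube-root problems}\label{seccube}

In cube-root problems the constant $L$ can be replaced by $1/c$. Efron's bootstrap and the Bayesian bootstrap are then valid at their nominal level.

Let the data be i.i.d.\ with a fixed law $P_X$. Let $t_0$ be an interior point of a bounded set $\mathcal T\subset\R^d$. Let $\{f_t:t\in\mathcal T\}$ be a uniformly bounded, suitably measurable VC-subgraph class with $f_{t_0}=0$. We impose conditions of the type introduced by Kim and Pollard \cite{kp90}.
\begin{enumerate}
\item[C1.] $P_Xf_t\le-\kappa\|t-t_0\|^2$ for some $\kappa>0$, and $P_Xf_t=-\frac12(t-t_0)'A(t-t_0)+o(\|t-t_0\|^2)$ for a symmetric matrix $A$.
\item[C2.] $P_X\sup_{\|t-t_0\|\le\delta}f_t^2\le K\delta$ for all $\delta>0$, and $P_X(f_s-f_t)^2\le K\|s-t\|$.
\item[C3.] $\delta^{-1}P_X(f_{t_0+\delta s}-f_{t_0+\delta t})^2\to v(s-t)$ as $\delta\downarrow0$, where $v(s)>0$ for $s\ne0$.
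\end{enumerate}
Let $\widehat t^\ast$ maximize over $\mathcal T$, up to $o_P(n^{-2/3})$, a criterion
\begin{equation}\label{crit}
\Pn f_t+n^{-1/3}b'(t-t_0)+R_n(t),\qquad\text{where}\quad\sup_t\frac{|R_n(t)|}{n^{-2/3}+\|t-t_0\|^2}=o_P(1).
\end{equation}
The fixed vector $b$ and the remainder $R_n$ are needed in Section \ref{cox}. Let $\G,\G_1,\G_2,\dots$ be independent centered continuous Gaussian processes on $\R^d$, each vanishing at $0$ and having increment variance $v(s-t)$. Write $\Gamma(y)$ for the maximizer of $y(s)-s'As/2$, and $b'\cdot$ for the function $s\mapsto b's$.

\begin{theorem}\label{cube}
Assume \textup{W3} and \textup{C1--C3}, and fix a nonzero $u\in\R^d$.
\begin{enumerate}
\item[\textup{(i)}] Let $\widehat t^{\ast1},\dots,\widehat t^{\ast k}$ be computed from the same data and $k$ independent copies of $W$. Then, jointly in $j\le k$,
\[
n^{1/3}(\widehat t^{\ast j}-t_0)\stackrel d\longrightarrow\Gamma(\G+c\G_j+b'\cdot).
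\]
Each limit has the law of $\Gamma(\G+c\G_1)+A^{-1}b$, and $u'\Gamma(\G+c\G_1)$ has no atoms.
\item[\textup{(ii)}] Let $b=0$, $\ts=u'\widehat t^\ast$ and $\tau_0=u't_0$. Then $U_n^-$ and $U_n^+$ converge in distribution to a variable in $\mathcal C(1/c)$ that is symmetric about $1/2$. If $c=1$, then for every $\beta\in(0,1/2)$,
\begin{equation}\label{oneside}
\limsup_{n\to\infty}P(\tau_0<\tau^\ast_\beta)\le\beta,\qquad\limsup_{n\to\infty}P(\tau_0>\tau^\ast_{1-\beta})\le\beta .
\end{equation}
\end{enumerate}
\end{theorem}

The proof is in Appendix \ref{pfcube}. For Efron's weights, limits of the form in (i) are known \cite{ah05,lm06,k08,sbw10}, and were used there to show that the bootstrap is inconsistent. The new statement is (ii).

\begin{remark}
For $d=c=1$, the limit in (ii) is the Bayes--Chernoff law that governs the coverage of the credible intervals of Chakraborty and Ghosal \cite{cg21}. Theorem \ref{cube} thus proves that their limiting coverage is at least the credibility level, which had been observed numerically.
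\end{remark}

\section{Examples}\label{examples}

The first two examples use Theorem \ref{cube}. The third uses Corollary \ref{half}, in a generality in which no rate or limit law is assumed or derived.

\subsection{Cox regression model with current status data}\label{cox}

We observe $X=(C,\delta,Z)$, where $\delta\in\{0,1\}$ and
\[
P(\delta=1\mid C,Z)=1-\exp\{-\eta_0(C)e^{\theta_0'Z}\}.
\]
The criterion is the log-likelihood, and $\eta$ ranges over the nondecreasing functions with values in $[0,M]$. The target is $\lambda_0=\eta_0(t_0)$.

Assume that $Z$ is bounded, and that $C$ has a continuous positive density $p_C$ on its support $\mathcal T$, a compact interval with $t_0$ in its interior. Assume also that $0<\lambda_0<M$, that $\eta_0'(t_0)$ exists and is positive, and that the law of $Z$ given $C=t$ is weakly continuous at $t_0$. Finally, assume
\begin{equation}\label{thetarate}
\widehat\theta^\ast-\theta_0=o_P(n^{-1/3}).
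\end{equation}
Under the usual conditions for this model, the stronger rate $O_P(n^{-1/2})$ is given by \cite{h96} for half-sampling, and by Theorem 1 and Section 6.2 of \cite{ch10} for general weights.

\begin{proposition}
Assume \textup{W3} with $c=1$. Then \textup{(\ref{oneside})} holds for $\ts=\widehat\eta^\ast(t_0)$ and $\tau_0=\eta_0(t_0)$. In particular $\BC(\alpha)$ has asymptotic coverage at least $1-\alpha$. Its length is $O_P(n^{-1/3})$.
\end{proposition}

\begin{proof}
The derivative of the log-likelihood of one observation with respect to $\lambda=\eta(C)$ is
\[
Q(\theta,\lambda)=e^{\theta'Z}\Bigl\{\frac{\delta}{1-\exp(-\lambda e^{\theta'Z})}-1\Bigr\}.
\]
It is nonincreasing in $\lambda$. Near $(\theta_0,\lambda_0)$ it is bounded, with bounded first and second derivatives. Fix $x\in\R$, and put $\lambda_n=\lambda_0+xn^{-1/3}$ and $\chi_t=1\{C\ge t\}-1\{C\ge t_0\}$.

We start with the usual switching argument. The set $B_0=\{t\in\mathcal T:\widehat\eta^\ast(t)>\lambda_n\}$ is an upper interval of $\mathcal T$. Let $B$ be another one. If $B\subset B_0$, we may slightly lower $\widehat\eta^\ast$ at the observations in $B_0\setminus B$ without violating the constraints. If $B\supset B_0$, we may slightly raise it at those in $B\setminus B_0$. Neither change increases the weighted likelihood. Since $Q$ is nonincreasing in $\lambda$, it follows that $B_0$ maximizes $\Pn Q(\widehat\theta^\ast,\lambda_n)1\{C\in B\}$ over upper intervals $B$.

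Let $\widehat t^\ast=\inf B_0$, or $\max\mathcal T$ if $B_0$ is empty. Then $\widehat t^\ast$ maximizes $\Pn Q(\widehat\theta^\ast,\lambda_n)\chi_t$ up to $O_P(\max_iW_i/n)=O_P(n^{-3/4})$, and
\begin{equation}\label{switch}
\{\widehat t^\ast>t_0\}\subset\{\widehat\eta^\ast(t_0)\le\lambda_n\}\subset\{\widehat t^\ast\ge t_0\}.
\end{equation}

Take $f_t=Q(\theta_0,\lambda_0)\chi_t$. The function $\mu(t)=E\{Q(\theta_0,\lambda_0)\mid C=t\}$ has the sign of $t-t_0$ and a positive derivative at $t_0$. Since $P_Xf_t=-\int_{t_0}^t\mu p_C$, condition C1 holds. Conditions C2 and C3 hold with $v(s)=p_C(t_0)E\{Q(\theta_0,\lambda_0)^2\mid C=t_0\}|s|$.

To obtain the form (\ref{crit}), let $\dot Q=\partial_\lambda Q(\theta_0,\lambda_0)$ and $b_0=-p_C(t_0)E(\dot Q\mid C=t_0)>0$. By (\ref{thetarate}), uniformly in the observation,
\[
Q(\widehat\theta^\ast,\lambda_n)=Q(\theta_0,\lambda_0)+xn^{-1/3}\dot Q+o_P(n^{-1/3}).
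\]
Put $w_n(t)=n^{-1/3}+n^{1/3}(t-t_0)^2$. Then
\[
\sup_t\frac{\Pn|\chi_t|}{w_n(t)}=O_P(1),\qquad\sup_t\frac{|\Pn\dot Q\chi_t-b_0(t-t_0)|}{w_n(t)}=o_P(1).
\]
The first bound holds because $|\chi_t|/w_n(t)\le1/w_n(C)$ and $E\{1/w_n(C)\}\le\pi\sup p_C$. The second follows from $P_X\dot Q\chi_t=b_0(t-t_0)+o(|t-t_0|)$ and from (\ref{growth}) below, applied to the class $\{\dot Q\chi_t\}$. Hence (\ref{crit}) holds with $b=xb_0$.

By (\ref{switch}) and Theorem \ref{cube}(i),
\[
P\bigl(n^{1/3}\{\widehat\eta^\ast(t_0)-\lambda_0\}\le x\bigr)\to P\bigl(\Gamma(\G+\G_1)+xb_0/A>0\bigr),
\]
which is a continuous distribution function in $x$. With (\ref{length}) this gives the length. It also shows that $P(\widehat\eta^\ast(t_0)=\lambda_0)\to0$. Taking $x=0$ in (\ref{switch}), we see that the $p$-values $U_n^\pm$ of $\widehat\eta^\ast(t_0)$ differ by $o_P(1)$ from those of $-\widehat t^\ast$. They therefore have the limit in Theorem \ref{cube}(ii), from which (\ref{oneside}) follows as in that theorem.
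\end{proof}

\subsection{Binary choice model}\label{score}

Let $Y=1\{D+\theta_0'Z\ge\xi\}$, where the law of $\xi$ given $(D,Z)$ is unknown and has median zero. The maximum score estimator maximizes the empirical mean of
\[
f_\theta=(2Y-1)\bigl(1\{D+\theta'Z\ge0\}-1\{D+\theta_0'Z\ge0\}\bigr)
\]
over a compact set with $\theta_0$ in its interior.

Suppose that $Z$ has compact support and $EZZ'$ is nonsingular. Suppose that $D+\theta_0'Z$ has a bounded, continuous and positive conditional density $p(y\mid z)$. The function $r(y,z)=E(2Y-1\mid D+\theta_0'Z=y,Z=z)$ satisfies $yr(y,z)\ge0$. Suppose that it has a continuous derivative $\dot r$ in $y$, with $\dot r(0,z)>0$. Then
\[
P_Xf_\theta=-E\int_0^{-(\theta-\theta_0)'Z}r(y,Z)p(y\mid Z)\,dy ,
\]
which is nonincreasing along rays from $\theta_0$. Conditions C1--C3 follow, with
\[
A=E\{\dot r(0,Z)p(0\mid Z)ZZ'\},\qquad v(s)=E\{p(0\mid Z)|s'Z|\}.
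\]
By Theorem \ref{cube} and (\ref{length}), Efron's percentile interval for any linear combination $u'\theta_0$ has asymptotic coverage at least $1-\alpha$ and length $O_P(n^{-1/3})$. This holds in spite of the inconsistency proved in \cite{ah05}.

\subsection{Partially linear models}

Let $Y=\theta_0D+\eta_0(Z)+\xi$, where $\xi$ is independent of $D$ given $Z$. Put $h(Z)=E(D\mid Z)$, $V=D-h(Z)$ and $R=Y-\theta_0D$. Assume $|V|\le K$ and $E(V^2\mid Z)\ge v_0>0$. Let $T_m$ be the first component of a minimizer of
\[
\sum_{j\le m}\rho\bigl(Y_j-\theta D_j-\eta(Z_j)\bigr)+\mathrm{pen}(\eta),\qquad\theta\in\R,\ \eta\in\mathcal H .
\]
Here $\rho$ is convex, $\rho'$ is $1$-Lipschitz and $\rho'(0)=0$. The class $\mathcal H$ and the penalty are convex and may depend on $m$. We require them to be invariant under adding multiples of $h$. In a randomized experiment $h$ is constant, and it suffices to have a free intercept. We assume that all minimizers used below exist. Nothing is assumed about the entropy of $\mathcal H$ or about its distance from $\eta_0$.

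Take $m+1$ observations and fix $\theta=\theta_0$. Let $\widetilde\eta$ minimize the criterion over all of them, and let $\widetilde\eta^{(i)}$ minimize it with observation $i$ omitted. These fits are functions of the pairs $(Z_j,R_j)$. Put $r_j=R_j-\widetilde\eta(Z_j)$ and $r_j^{(i)}=R_j-\widetilde\eta^{(i)}(Z_j)$.

\begin{proposition}
Suppose that
\begin{equation}\label{nointerp}
\frac{\log m\,\max_i\,(r_i^{(i)})^2}{\sum_j\rho'(r_j)^2}\to0\quad\text{in probability},
\end{equation}
where the ratio is infinite if the denominator vanishes. Then \textup{M} and \textup{J} hold with $\tau_0=\theta_0$, so that Corollary \ref{half} applies.
\end{proposition}

Condition (\ref{nointerp}) essentially excludes only fits that interpolate the data. For instance, take least squares in a randomized experiment, with a free intercept. Let $\mathcal H$ be \emph{any} convex class whose members have oscillation at most a fixed $B$. Suppose that $R$ has a fixed law with a finite third moment, whose support has diameter greater than $B$. The residuals of each fit sum to zero, so $|r_i^{(i)}|\le2\max_j|R_j|+B=O_P(m^{1/3})$. The fitted values lie in an interval of length $B$, so $\sum_jr_j^2$ is at least of order $m$. Hence (\ref{nointerp}) holds, even when $\widehat\eta$ is inconsistent.

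\begin{proof}
Put $e_j=\rho'(r_j)$. Put $e_j^{(i)}=\rho'(r_j^{(i)})$ for $j\ne i$, and $e_i^{(i)}=0$. Optimality of $\widetilde\eta^{(i)}$ gives
\begin{equation}\label{kkt}
\mathrm{pen}(\eta)-\mathrm{pen}(\widetilde\eta^{(i)})\ge\sum_je_j^{(i)}(\eta-\widetilde\eta^{(i)})(Z_j)\qquad\text{for all }\eta\in\mathcal H ,
\end{equation}
and the same holds without superscripts. Taking $\eta=\widetilde\eta^{(i)}\pm h$ shows that $\sum_je_j^{(i)}h(Z_j)=0$. Hence
\[
S^{(i)}:=\sum_je_j^{(i)}D_j=\sum_je_j^{(i)}V_j .
\]
By (\ref{kkt}) and convexity of $\rho$, the criterion without observation $i$ exceeds its value at $(\theta_0,\widetilde\eta^{(i)})$ by at least $-(\theta-\theta_0)S^{(i)}$ at every $(\theta,\eta)$. Its $\theta$-derivative at that point is $-S^{(i)}$. So whenever $S^{(i)}\ne0$, the error of the $i$th leave-one-out estimate has the sign of $S^{(i)}$.

Now add (\ref{kkt}) at $\eta=\widetilde\eta$ to its version without superscripts at $\eta=\widetilde\eta^{(i)}$. This gives $\sum_j(e_j-e_j^{(i)})(r_j^{(i)}-r_j)\ge0$. Since $\{\rho'(x)-\rho'(y)\}(x-y)\ge\{\rho'(x)-\rho'(y)\}^2$, and in particular $e_ir_i\ge e_i^2$, we obtain
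\[
\|e-e^{(i)}\|^2\le e_i^2+e_i(r_i^{(i)}-r_i)\le e_ir_i^{(i)} .
\]
As $|e_i|\le\|e-e^{(i)}\|$, it follows that $|e_i|\le\|e-e^{(i)}\|\le|r_i^{(i)}|$.

Given all the pairs $(Z_j,R_j)$, the vectors $e$ and $e^{(i)}$ are fixed, and the $V_j$ are independent, centered and bounded. Let $S=\sum_je_jV_j$, whose conditional variance is at least $v_0\|e\|^2$. By (\ref{nointerp}), $\max_i|e_i|=o_P(\|e\|)$. The Berry--Esseen theorem shows that $S$, divided by its conditional standard deviation, is asymptotically standard normal. Hoeffding's inequality, a union bound and (\ref{nointerp}) give $\max_i|S-S^{(i)}|=o_P(\|e\|)$. So with probability tending to one all the $S^{(i)}$ are nonzero and have the sign of $S$. This proves J and M.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{cover}}\label{proofs}

By W2 there is a sequence $\varepsilon_n\to0$ such that $|n_0/n-(1-q)|\le\varepsilon_n$ with probability tending to one. Conditioning the weights on this event preserves W1. It changes $U_n$ and all the $d_i$ by $o(1)$, uniformly in the data and in $i$. In proving Theorem \ref{main} we may therefore assume that the event is sure. Then, for large $n$, the $i$th entry of $W^{(i)}$ is always zero. By admissibility,
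\begin{equation}\label{free}
U_n-d_i=E^\ast F(W^{(i)})\quad\text{does not depend on }X_i .
\end{equation}

We need two lemmas, which are proved in Appendices \ref{pfgrad} and \ref{pfbob}. The first uses only the randomness of the weights. It bounds the Euclidean norm of $d=(d_1,\dots,d_n)$ in terms of the $p$-value itself.

\begin{lemma}\label{grad}
Under the assumptions of Theorem \ref{main} and the reduction above,
\[
\|d\|\le K\qquad\text{and}\qquad\|d\|\le L\,I(U_n)+o_P(1).
\]
\end{lemma}

The second uses only the independence of the data.

\begin{lemma}\label{bob}
Let $0<\delta<1/2$. Let $Y,Y_1,\dots,Y_n$ be functions of independent variables $X_1,\dots,X_n$, with values in $[\delta,1-\delta]$, such that $Y_i$ does not depend on $X_i$. Then
\[
I(EY)\le E\Bigl\{I(Y)^2+\sum_i(Y-Y_i)^2\Bigr\}^{1/2}+K_\delta\sum_iE|Y-Y_i|^3,
\]
where $K_\delta$ depends only on $\delta$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
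Suppose that $U_n\to U$ in distribution along a subsequence. Let $h:[0,1]\to[\delta,1-\delta]$ be twice continuously differentiable. By (\ref{free}), Lemma \ref{bob} applies to $Y=h(U_n)$ and $Y_i=h(U_n-d_i)$. We have
\begin{equation}\label{taylor}
|Y-Y_i|\le\bigl(|h'(U_n)|+K\Delta_n\bigr)|d_i| .
\end{equation}
By Lemma \ref{grad} and N,
\[
\sum_i|Y-Y_i|^3\le K\Delta_n\|d\|^2=o_P(1),\qquad\Bigl\{\sum_i(Y-Y_i)^2\Bigr\}^{1/2}\le L|h'(U_n)|I(U_n)+o_P(1).
\]
Both left sides are bounded by constants. Taking expectations and passing to the limit gives
\begin{equation}\label{func}
I(Eh(U))\le EI(h(U))+L\,E\{|h'(U)|I(U)\}.
\end{equation}
Applying this to $\delta+(1-2\delta)h$ and letting $\delta\downarrow0$ extends (\ref{func}) to functions $h$ with values in $[0,1]$.

Fix $x\in\R$ and $\gamma>0$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, with $|\chi'|\le1+\gamma$. Take $h(u)=\chi(\{\Phi^{-1}(u)-x\}/\varepsilon)$. Both $I(h(u))$ and $h'(u)$ vanish unless $x<\Phi^{-1}(u)<x+\varepsilon$, and $|h'(u)|I(u)\le(1+\gamma)/\varepsilon$. With $G(x)=P(U\le\Phi(x))$, inequality (\ref{func}) yields
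\[
I(Eh(U))\le\Bigl\{1+\frac{L(1+\gamma)}\varepsilon\Bigr\}\{G(x+\varepsilon)-G(x)\}.
\]
Let $\varepsilon\downarrow0$, so that $Eh(U)\to G(x)$, and then let $\gamma\downarrow0$. We obtain $I(G(x))\le LG'(x)$ at every point where $G$ is differentiable.

Inequality (\ref{iso}) is trivial if $G(x)=0$ or $G(x+Lr)=1$. Otherwise $\Phi^{-1}\circ G$ is finite and nondecreasing on $[x,x+Lr]$, with derivative $G'/I(G)\ge1/L$ almost everywhere. The increment of a nondecreasing function is at least the integral of its derivative, so (\ref{iso}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
The function $H$ is continuous and strictly increasing on $\R$, with $H(0)<1/2$ and $H(\infty)=1-\beta>1-p$. So $a$ is well defined and positive.

Let $F$ be the convex combination of $F^-$ and $F^+$, with nonrandom coefficients, whose expectation is closest to $1/2$. It is admissible and satisfies N, and $U_n^-\le U_n\le U_n^+$. By (\ref{dual}), the event $\{\beta<U_n<1-\beta\}$ implies coverage. Take a subsequence along which the coverage probability tends to its lower limit and $U_n\to U$ in distribution. By the portmanteau theorem, that lower limit is at least $P(\beta<U<1-\beta)$. By (\ref{med}), $p\le EU\le1-p$. Theorem \ref{main} therefore gives the representation (\ref{rep}).

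Put $y=z/L$, $x_+=\inf\{x:g(x)\ge y\}$ and $x_-=\sup\{x:g(x)\le-y\}$, where $\inf\emptyset=\infty$ and $\sup\emptyset=-\infty$. Then
\[
P(\beta<U<1-\beta)=P(x_-<\zeta<x_+).
\]
We cannot have $x_+=-\infty$, since $EU<1-\beta$. If $x_+$ is finite, then $g(x)\ge\min(x+y-x_+,y)$ for all $x$, because $g$ is nondecreasing and $1$-Lipschitz. This gives $H(y-x_+)\le EU\le1-p=H(a)$. So $x_+\ge y-a$ in all cases. The same argument applied to $1-U$ gives $x_-\le-y+a$. The Lipschitz property also gives $x_+-x_-\ge2y$.

These three inequalities show that $[x_-+y,x_+-y]$ contains a point $b$ with $|b|\le a$. Hence
\[
P(x_-<\zeta<x_+)\ge\Phi(b+y)-\Phi(b-y)\ge\Phi(a+y)-\Phi(a-y).
\]
The last expression equals $2\Phi(y)-1-\int_0^a\{\varphi(y-s)-\varphi(y+s)\}\,ds$. The integral is at most $a^2\sup|\varphi'|\le a^2/4$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{half} and \ref{efron}]
For Corollary \ref{half}, Lemma \ref{check} gives N, and M is (\ref{med}) with $p=1/2$. With $L=1$ we have $H(0)=1/2-\beta^2/2$ and
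\[
H'(s)=\int_{-\infty}^{z-s}\varphi(x+s)\varphi(x)\,dx=\frac{e^{-s^2/4}}{2\sqrt\pi}\,\Phi\bigl(\sqrt2(z-s/2)\bigr).
\]
If $\beta\le0.1$ and $0\le s\le2\beta^2$, then $z>1.28$ and $s\le0.02$, so $H'(s)>1/4$. Hence $a\le2\beta^2$ and $a^2/4\le\alpha^4/16$.

For Corollary \ref{efron} we have $L=\sqrt{e-1}$ and $\beta=0.005$, so $z/L>1.965$. Moreover
\[
H(s)\ge\Phi(s\sqrt q)-\beta\{1-\Phi(z/L-s)\},
\]
and the right side exceeds $0.5005$ at $s=0.002$. So $a<0.002$, and the lower limit of the coverage is at least $2\Phi(1.965)-1-10^{-6}>0.95$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{grad}}\label{pfgrad}

Summing (\ref{swap}) over $k$ gives
\[
d_i=E^\ast\bigl[F(W)\bigl(1-(n/n_0)1\{W_i=0\}\bigr)\bigr].
\]
In particular $\sum_id_i=0$. For a unit vector $u$ with $\sum_iu_i=0$ we have
\[
u'd=E^\ast(FS_u),\qquad S_u=-\frac n{n_0}\sum_iu_i1\{W_i=0\}.
\]
Given $n_0$, the indices with zero weight form a simple random sample. So $S_u$ has conditional mean zero and conditional variance $n(n-n_0)/\{n_0(n-1)\}$, which tends to $L^2$ uniformly. Taking $u=d/\|d\|$ and using the Cauchy--Schwarz inequality gives $\|d\|\le K$.

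H\'ajek's theorem \cite{h60} shows that such a sample sum, once standardized, is asymptotically normal if $\max_i|u_i|\to0$ and $n_0/n$ stays away from $0$ and $1$. Choose $\delta_n\to0$ with $P(\Delta_n>\delta_n^2)\to0$. Let $\omega_n$ be the supremum of the $L_1$-Wasserstein distance between the laws of $S_u$ and $L\zeta$, over all $u$ as above with $\max_i|u_i|\le\delta_n$ (zero if there is no such $u$). The theorem applies to every sequence of such vectors, and second moments are bounded. Hence $\omega_n\to0$.

Fix data with $\Delta_n\le\delta_n^2$. Either $\|d\|\le\delta_n$, or $u=d/\|d\|$ satisfies $\max_i|u_i|\le\delta_n$. In the second case, enlarge the space of the weights so that it carries a standard normal $\zeta$ with $E^\ast|S_u-L\zeta|\le\omega_n$. Then
\[
\|d\|\le L\,E^\ast(F\zeta)+\omega_n .
\]
If $0<U_n<1$, put $t=\Phi^{-1}(1-U_n)$. Taking expectations in $(F-1\{\zeta>t\})(\zeta-t)\le0$ gives $E^\ast(F\zeta)\le\varphi(t)=I(U_n)$. If $U_n\in\{0,1\}$, then $F$ is a.s.\ constant and $E^\ast(F\zeta)=0$. So $\|d\|\le LI(U_n)+\omega_n+\delta_n$ with probability tending to one. \qed

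\subsection{Proof of Lemma \ref{bob}}\label{pfbob}

For $y_0\in[\delta,1-\delta]$, consider the function $y\mapsto\{I(y)^2+(y-y_0)^2\}^{1/2}$ on $[\delta,1-\delta]$. At $y_0$ it has value $I(y_0)$, first derivative $I'(y_0)$ and second derivative $I''(y_0)+1/I(y_0)=0$. Its third derivative is bounded uniformly in $y$ and $y_0$. Hence
\begin{equation}\label{point}
\{I(y)^2+(y-y_0)^2\}^{1/2}\ge I(y_0)+I'(y_0)(y-y_0)-K_\delta|y-y_0|^3 .
\end{equation}

Let $E_k$ denote conditional expectation given $X_1,\dots,X_k$. Put
\[
M_k=E_kY,\qquad e_{ki}=E_k(Y-Y_i),\qquad\Psi_k=\Bigl\{I(M_k)^2+\sum_{i\le k}e_{ki}^2\Bigr\}^{1/2}.
\]
Since $Y_k$ does not depend on $X_k$, independence gives $E_kY_k=E_{k-1}Y_k$. Thus $e_{kk}=M_k-y_0$, where $y_0=E_{k-1}Y_k$ is a function of $X_1,\dots,X_{k-1}$. Let $A_k=\{I(M_k)^2+e_{kk}^2\}^{1/2}$. By (\ref{point}) and the concavity of $I$,
\begin{align*}
E_{k-1}A_k&\ge I(y_0)+I'(y_0)(M_{k-1}-y_0)-K_\delta E_{k-1}|e_{kk}|^3\\
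&\ge I(M_{k-1})-K_\delta E_{k-1}|e_{kk}|^3 .
\end{align*}
Now $\Psi_k$ is the Euclidean norm of $(A_k,e_{k1},\dots,e_{k,k-1})$. The norm is convex, and it is nondecreasing and $1$-Lipschitz in a nonnegative coordinate. Jensen's inequality therefore gives
\[
E_{k-1}\Psi_k\ge\bigl\|(E_{k-1}A_k,e_{k-1,1},\dots,e_{k-1,k-1})\bigr\|\ge\Psi_{k-1}-K_\delta E_{k-1}|e_{kk}|^3 .
\]
Take expectations and sum over $k$. The lemma follows because $\Psi_0=I(EY)$, $\Psi_n^2=I(Y)^2+\sum_i(Y-Y_i)^2$ and $E|e_{kk}|^3\le E|Y-Y_k|^3$. \qed

\subsection{Proof of Theorem \ref{exact}}

Write $U_n=U_n^+$. By (\ref{dual}), the second statement in (a) says that $U_n\to\Phi(\zeta)$ in distribution.

Assume (b). By Feller's theorem the array $\psi_n(X_i)/\sqrt m$ satisfies the Lindeberg condition, so $\max_{i\le n}|\psi_n(X_i)|=o_P(\sqrt m)$. Lemma \ref{check}(i) gives N for $\widetilde F=1\{\sum_{i\in S}\psi_n(X_i)\ge0\}$, and Lemma \ref{check}(ii) transfers it to $F^+$. Two independent half-samples share $m/2+o_P(m)$ indices. By the Lindeberg--Feller theorem, the standardized sums over $k$ independent half-samples converge jointly to $(\zeta+\zeta_j)/\sqrt2$, $j\le k$, where the $\zeta_j$ are independent copies of $\zeta$. Hence
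\[
EU_n^k\to P(\zeta+\zeta_j\ge0\text{ for all }j\le k)=E\Phi(\zeta)^k
\]
for every $k$, which proves (a).

Assume (a). Let $\chi_R$ be smooth and odd with $|\chi_R'|\le1$, equal to the identity on $[-R,R]$ and constant on $[R+1,\infty)$. Put $h=\chi_R\circ\Phi^{-1}$, $Y=h(U_n)$ and $Y_i=h(U_n-d_i)$. Since $|h'|I\le1$, inequality (\ref{taylor}) and Lemma \ref{grad} give $\sum_iE(Y-Y_i)^2\le1+o(1)$.

Let $\sigma_k^2$ be the variance of the term of order $k$ in the Hoeffding decomposition of $Y$. Then
\[
\sum_kk\sigma_k^2=\sum_iE\operatorname{Var}(Y\mid X_j,\,j\ne i)\le\sum_iE(Y-Y_i)^2 ,
\]
and therefore
\[
\sum_{k\ge2}\sigma_k^2\le1-\operatorname{Var}Y+o(1)=1-\operatorname{Var}\chi_R(\zeta)+o(1).
\]
Now let $R=R_n\to\infty$ slowly. Then $EY\to0$, $\operatorname{Var}Y\to1$, and $Y$ differs from its first-order term by $o(1)$ in $L_2$. Also $Y=\Phi^{-1}(U_n)$ with probability tending to one. By symmetry the first-order term is a sum of i.i.d.\ variables. After normalizing it we obtain $\psi_n$, with mean zero and variance one, such that
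\[
Y_n''=n^{-1/2}\sum_{i\le n}\psi_n(X_i)=\Phi^{-1}(U_n)+o_P(1).
\]
In particular $Y_n''\to\zeta$ in distribution. Feller's theorem gives the Lindeberg condition, so $Y_n'\to\zeta$ in distribution as well.

Let $F_0=1\{T_m(X_1,\dots,X_m)\le\tau_0\}$. By independence, symmetry and uniform integrability,
\[
\sqrt{m/n}\,E(F_0Y_n')=E(F_0Y_n'')=E(U_nY_n'')\to E\{\zeta\Phi(\zeta)\}=\frac1{2\sqrt\pi}.
\]
Thus $E(F_0Y_n')\to(2\pi)^{-1/2}$, which is also the limit of $E\max(Y_n',0)$. The difference of these two expectations is $E[|Y_n'|;\,F_0\ne1\{Y_n'\ge0\}]$. Since it tends to zero and $\zeta$ has no atom at zero, (b) follows. \qed

\subsection{Proof of Theorem \ref{cube}}\label{pfcube}

\emph{Step 1: maximal inequalities.} Put $\G_n^\ast(s)=n^{2/3}(\Pn-P_X)f_{t_0+n^{-1/3}s}$. For a class $\mathcal F$, let
\[
e_k(\mathcal F)=E\sup_{f\in\mathcal F}\Bigl|\sum_{i\le k}\{f(X_i)-P_Xf\}\Bigr|,
\]
which is nondecreasing in $k$ by Jensen's inequality. Let $N(x)=\#\{i:W_i>x\}$. Writing $W_i=\int_0^\infty1\{W_i>x\}\,dx$ gives
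\begin{equation}\label{layer}
E\sup_{f\in\mathcal F}\Bigl|\sum_iW_i\{f(X_i)-P_Xf\}\Bigr|\le\int_0^\infty Ee_{N(x)}(\mathcal F)\,dx .
\end{equation}
By W3, $E\sqrt{N(x)}\le K\sqrt n\min(1,x^{-2})$. For a VC-subgraph class, the $L_2$-norm of the supremum of the empirical process is at most a constant times the $L_2$-norm of the envelope \cite[Theorem 2.14.1]{vw96}. With C2 this gives $e_k\le K\sqrt{k\delta}$ for the class $\{f_t:\|t-t_0\|\le\delta\}$. Hence $E\sup_{\|s\|\le r}|\G_n^\ast(s)|\le K\sqrt r$. Summing over dyadic values of $r$,
\begin{equation}\label{growth}
\sup_s\frac{|\G_n^\ast(s)|}{1+\|s\|}=O_P(1).
\end{equation}
Of C1--C3, this uses only the envelope bound in C2.

Let $\omega_n(\varepsilon)$ be the expected $\varepsilon$-modulus of continuity on $\{\|s\|\le r\}$ of the same process with all weights equal to one. That process is asymptotically equicontinuous by \cite[Theorem 2.11.22]{vw96}, whose envelope, continuity and entropy conditions follow from boundedness, C2 and the VC property. Its supremum is bounded in $L_2$. Hence $\lim_{\varepsilon\downarrow0}\limsup_n\omega_n(\varepsilon)=0$. By (\ref{layer}), the expected modulus of $\G_n^\ast$ is at most
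\[
\int_0^\infty\min\{\omega_n(\varepsilon),K_rx^{-2}\}\,dx=2\sqrt{K_r\omega_n(\varepsilon)} .
\]
So $\G_n^\ast$ is asymptotically equicontinuous on compact sets.

\emph{Step 2: convergence.} For independent copies $W^j$ of $W$, we have $n^{-1}\sum_iW_i^jW_i^l\to1+c^21\{j=l\}$ in probability. For $j=l$ this is W3. For $j\ne l$, the variable $n^{-1}\sum_i(W_i^j-1)(W_i^l-1)$ has second moment $(\operatorname{Var}W_1)^2/(n-1)$ by W1.

Given the weights, a finite linear combination of values of the processes $\G_n^{\ast j}$ is a sum of independent centered terms, whose fourth moments add up to $O_P(n^{-2/3})$. Lyapunov's theorem, C3 and Step 1 show that $(\G_n^{\ast j})_{j\le k}$ converges in distribution to $(\G+c\G_j)_{j\le k}$, uniformly on compact sets. The limits inherit the linear growth bound (\ref{growth}).

After multiplication by $n^{2/3}$, the criterion (\ref{crit}) at $t=t_0+n^{-1/3}s$ is at most $O_P(1)(1+\|s\|)-(\kappa-o_P(1))\|s\|^2$, and it is $o_P(1)$ at $s=0$. So $n^{1/3}(\widehat t^\ast-t_0)=O_P(1)$. A continuous Gaussian process with nondegenerate increments has a.s.\ at most one maximizer \cite[Lemma 2.6]{kp90}. The argmax theorem \cite[Theorem 3.2.2]{vw96}, applied to the sum of the $k$ criteria on $\R^{dk}$, now gives the convergence in (i). The shift by $A^{-1}b$ follows by completing the square, because the increments of $\G$ are stationary.

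\emph{Step 3: no atoms.} We use the Cameron--Martin theorem, following an idea of \cite{ccjn25}. Since $\G+c\G_1$ is a multiple of $\G$ in law, it suffices to treat $\G$ for a general $v$.

The function $v$ is continuous, even, negative definite and positively homogeneous of degree one. So $e^{-v}$ is the characteristic function of a symmetric $1$-stable law, and $v(s)=\int|s'x|\,\nu(dx)$ for a finite measure $\nu$ on the unit sphere. The matrix $\Sigma=\int xx'\,\nu(dx)$ is nonsingular by C3. We can realize $\G(s)$ as the integral of
\[
k_s(x,y)=1\{0<y\le s'x\}-1\{s'x<y\le0\}
\]
against white noise with intensity $\nu(dx)\,dy$. The function
\[
h_R(s)=\iint k_s(x,y)\,x'\Sigma^{-1}b\;1\{|y|\le R\}\,\nu(dx)\,dy
\]
then lies in the Cameron--Martin space of $\G$. It equals $b's$ for $\|s\|\le R$, and $|h_R(s)|\le K\|s\|$ with $K$ free of $R$. Therefore $\Gamma(\G+h_R)=\Gamma(\G+b'\cdot)$ with probability tending to one as $R\to\infty$.

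Choose $x_0$ with $P(u'\Gamma(\G)=x_0)=0$. The laws of $\G+h_R$ and $\G$ are equivalent, so $P(u'\Gamma(\G+h_R)=x_0)=0$. Letting $R\to\infty$ gives $P(u'\Gamma(\G)=x_0-u'A^{-1}b)=0$. Since $b$ is arbitrary, there are no atoms.

\emph{Step 4: contraction.} Let $b=0$ and put $\Lambda(y)=P(u'\Gamma(y+c\G_1)\le0)$ for a continuous function $y$. The $k$th moment of $U_n^+$ is the probability that $k$ replicates of $\ts$ are all at most $\tau_0$, and similarly for $U_n^-$. By (i), both moments tend to $E\Lambda(\G)^k$. So $U_n^\pm\to U=\Lambda(\G)$ in distribution.

Let $\mathcal K$ be the unit ball of the Cameron--Martin space of $\G$. For $h\in r\mathcal K$, the Cameron--Martin formula and the Neyman--Pearson lemma give
\[
\Lambda(y+h)\le\Phi\bigl(\Phi^{-1}(\Lambda(y))+r/c\bigr).
\]
Hence the set $B=\{\Lambda\le\Phi(x)\}$ satisfies $B+r\mathcal K\subset\{\Lambda\le\Phi(x+r/c)\}$. Borell's inequality \cite{b75} states that the inner probability of $\{\G\in B+r\mathcal K\}$ is at least $\Phi(\Phi^{-1}(P(\G\in B))+r)$. This is (\ref{iso}) with $L=1/c$.

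The reflection $y(s)\mapsto y(-s)$ preserves the law of $\G$ and changes the sign of $\Gamma$. With Step 3, this shows that $U$ and $1-U$ have the same law. So (\ref{rep}) holds with $g(0)=0$, and $g(x)$ lies between $0$ and $x$. For $c=1$ and $\beta<1/2$ it follows that $P(U\le\beta)\le\beta$ and $P(U\ge1-\beta)\le\beta$. The portmanteau theorem and (\ref{dual}) now give (\ref{oneside}). \qed

\begin{thebibliography}{99}\small

\bibitem{ah05} Abrevaya, J. and Huang, J. (2005). On the bootstrap of the maximum score estimator. \emph{Econometrica} \textbf{73} 1175--1204.

\bibitem{bm00} Barthe, F. and Maurey, B. (2000). Some remarks on isoperimetry of Gaussian type. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{36} 419--434.

\bibitem{bpr99} Bertail, P., Politis, D. N. and Romano, J. P. (1999). On subsampling estimators with unknown rate of convergence. \emph{J. Amer. Statist. Assoc.} \textbf{94} 569--579.

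\bibitem{b97} Bobkov, S. G. (1997). An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space. \emph{Ann. Probab.} \textbf{25} 206--214.

\bibitem{b75} Borell, C. (1975). The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.} \textbf{30} 207--216.

\bibitem{ccjn25} Cattaneo, M. D., Cox, G. F., Jansson, M. and Nagasawa, K. (2025). Continuity of the distribution function of the argmax of a Gaussian process. arXiv:2501.13265.

\bibitem{cjn20} Cattaneo, M. D., Jansson, M. and Nagasawa, K. (2020). Bootstrap-based inference for cube root asymptotics. \emph{Econometrica} \textbf{88} 2203--2219.

\bibitem{cg21} Chakraborty, M. and Ghosal, S. (2021). Coverage of credible intervals in nonparametric monotone regression. \emph{Ann. Statist.} \textbf{49} 1011--1028.

\bibitem{c15} Cheng, G. (2015). Moment consistency of the exchangeably weighted bootstrap for semiparametric $M$-estimation. \emph{Scand. J. Stat.} \textbf{42} 665--684.

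\bibitem{ch10} Cheng, G. and Huang, J. Z. (2010). Bootstrap consistency for general semiparametric $M$-estimation. \emph{Ann. Statist.} \textbf{38} 2884--2915.

\bibitem{e92} Efron, B. (1992). Jackknife-after-bootstrap standard errors and influence functions. \emph{J. Roy. Statist. Soc. Ser. B} \textbf{54} 83--127.

\bibitem{es81} Efron, B. and Stein, C. (1981). The jackknife estimate of variance. \emph{Ann. Statist.} \textbf{9} 586--596.

\bibitem{gj23} Groeneboom, P. and Jongbloed, G. (2023). Credible intervals and bootstrap confidence intervals in monotone regression. arXiv:2307.16168.

\bibitem{h60} H\'ajek, J. (1960). Limiting distributions in simple random sampling from a finite population. \emph{Publ. Math. Inst. Hungar. Acad. Sci.} \textbf{5} 361--374.

\bibitem{h69} Hartigan, J. A. (1969). Using subsample values as typical values. \emph{J. Amer. Statist. Assoc.} \textbf{64} 1303--1317.

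\bibitem{h75} Hartigan, J. A. (1975). Necessary and sufficient conditions for asymptotic joint normality of a statistic and its subsample values. \emph{Ann. Statist.} \textbf{3} 573--580.

\bibitem{h96} Huang, J. (1996). Efficient estimation for the proportional hazards model with interval censoring. \emph{Ann. Statist.} \textbf{24} 540--568.

\bibitem{kkmo07} Khot, S., Kindler, G., Mossel, E. and O'Donnell, R. (2007). Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? \emph{SIAM J. Comput.} \textbf{37} 319--357.

\bibitem{kp90} Kim, J. and Pollard, D. (1990). Cube root asymptotics. \emph{Ann. Statist.} \textbf{18} 191--219.

\bibitem{k08} Kosorok, M. R. (2008). Bootstrapping the Grenander estimator. In \emph{Beyond Parametrics in Interdisciplinary Research}. IMS Collections \textbf{1} 282--292.

\bibitem{kbw24} Kuchibhotla, A. K., Balakrishnan, S. and Wasserman, L. (2024). The HulC: confidence regions from convex hulls. \emph{J. R. Stat. Soc. Ser. B} \textbf{86} 586--622.

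\bibitem{lm06} L\'eger, C. and MacGibbon, B. (2006). On the bootstrap in cube root asymptotics. \emph{Canad. J. Statist.} \textbf{34} 29--44.

\bibitem{lh26} Lin, Z. and Han, F. (2026). Bootstrap consistency for general double/debiased machine learning estimators. arXiv:2604.17239.

\bibitem{moo10} Mossel, E., O'Donnell, R. and Oleszkiewicz, K. (2010). Noise stability of functions with low influences: invariance and optimality. \emph{Ann. of Math.} \textbf{171} 295--341.

\bibitem{pk24} Paul, M. and Kuchibhotla, A. K. (2024). Inference for median and a generalization of HulC. arXiv:2403.06357.

\bibitem{pr94} Politis, D. N. and Romano, J. P. (1994). Large sample confidence regions based on subsamples under minimal assumptions. \emph{Ann. Statist.} \textbf{22} 2031--2050.

\bibitem{pw93} Pr{\ae}stgaard, J. and Wellner, J. A. (1993). Exchangeably weighted bootstraps of the general empirical process. \emph{Ann. Probab.} \textbf{21} 2053--2086.

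\bibitem{sbw10} Sen, B., Banerjee, M. and Woodroofe, M. (2010). Inconsistency of bootstrap: the Grenander estimator. \emph{Ann. Statist.} \textbf{38} 1953--1977.

\bibitem{sbw24} Soloff, J. A., Barber, R. F. and Willett, R. (2024). Bagging provides assumption-free stability. \emph{J. Mach. Learn. Res.} \textbf{25}.

\bibitem{tw24} Tang, Z. and Westling, T. (2024). Consistency of the bootstrap for asymptotically linear estimators based on machine learning. Preprint.

\bibitem{tydh26} Tran, L., Ye, T., Ding, P. and Han, F. (2026). Generative modeling for the bootstrap. arXiv:2602.17052.

\bibitem{vw96} van der Vaart, A. W. and Wellner, J. A. (1996). \emph{Weak Convergence and Empirical Processes}. Springer, New York.

\bibitem{wg23} Wang, K. and Ghosal, S. (2022). Coverage of credible intervals in Bayesian multivariate isotonic regression. arXiv:2211.12566.

\bibitem{w90} Wu, C. F. J. (1990). On the asymptotic properties of the jackknife histogram. \emph{Ann. Statist.} \textbf{18} 1438--1452.

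\end{thebibliography}

\end{document}
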